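# The Singer conjecture for groups with hierarchies, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Okun and Schreve proved the Singer conjecture for groups admitting a hierarchy in dimensions at most four. We remove the restriction on the dimension. In particular, the Singer conjecture holds for all closed Haken $n$-manifolds and all Coxeter groups whose nerve is a sphere, and the Charney–Davis conjecture holds for flag spheres of every odd dimension.

## 1. Introduction

The Singer conjecture predicts that if $G$ acts properly and cocompactly on a contractible $n$-manifold without boundary, then $b_i^{(2)}(G)=0$ for $i\ne n/2$.

Following [OS], a *hierarchy* for a proper cocompact action on a contractible manifold $M$, possibly with boundary, is a sequence $M=M_0,\dots,M_{r+1}$. Here $M_{i+1}$ is $M_i$ cut open along an invariant collared hypersurface $F_i$. The components of all $M_i$ and $F_i$ are contractible, and those of $M_{r+1}$ are compact. Throughout, groups are countable and actions on manifolds are cellular, with $\partial M$ a subcomplex.

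### Previous results

Okun and Schreve [OS] proved the Singer conjecture for groups with hierarchies when $n\le4$, and deduced it for Coxeter groups whose nerve triangulates $S^3$. The right-angled case is due to Davis and Okun [DO], and gives the Charney–Davis conjecture [CD] for $S^3$. A recent preprint [OAI] proves the Singer conjecture for all closed aspherical $4$-manifolds.

For $n\ge5$ the conjecture is known for certain geometric classes, such as locally symmetric and Kähler hyperbolic manifolds [Lü, Ch. 11]. It has remained open for hierarchies, and even for right-angled Coxeter groups. For the latter, Avramidi, Okun and Schreve proved it for special nerves, including barycentric subdivisions of odd-dimensional spheres [AOS2]. They also reduced a mod 2 version to minimal flag spheres [AOS3].

### New results

**Theorem A.** *Let $G$ act with a hierarchy on a contractible $n$-manifold $M$, where $n$ is arbitrary. Then $b_i^{(2)}(G)=0$ for $i>n/2$. If $\partial M=\emptyset$, then $b_i^{(2)}(G)=0$ for all $i\neq n/2$.*

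Only an algebraic hierarchy is needed. Let $\mathcal T_0$ consist of the trivial group. Put $G$ in $\mathcal T_{m+1}$ if either

- $G$ acts without inversions on a tree with all vertex stabilizers in $\mathcal T_m$, or
- $G$ has a normal subgroup in $\mathcal T_m$ of index at most $m+2$.

The classes $\mathcal T_m$ increase with $m$ and are closed under subgroups. Their union $\mathcal T$ is also closed under finite extensions, and under amalgams and HNN extensions over arbitrary subgroups.

**Theorem B.** *Let $G\in\mathcal T$.*

1. *The conclusions of Theorem A hold for every proper cocompact action of $G$ on a contractible $n$-manifold.*
2. *If $G$ is an integral Poincaré duality group of dimension $n$, then $b_i^{(2)}(G)=0$ for $i\ne n/2$.*

**Corollary C.** *The following hold in every dimension.*

1. *The Singer conjecture holds for closed Haken $n$-manifolds. It also holds for closed aspherical manifolds whose fundamental group virtually embeds in a finitely generated right-angled Artin group.*
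2. *If the nerve of a Coxeter group $W$ triangulates $S^{n-1}$, or is an integral generalized homology $(n-1)$-sphere, then $b_i^{(2)}(W)=0$ for $i\ne n/2$.*
3. *(Charney–Davis conjecture.) If $L$ is a flag triangulation of $S^{2m-1}$, or a flag integral generalized homology $(2m-1)$-sphere, with $f_i$ faces of dimension $i$, then*
$$(-1)^m\Big(1+\sum_{i\geq 0}(-\tfrac12)^{i+1}f_i\Big)\ge0 .$$

We do not use [OAI], and we make no claim about groups outside $\mathcal T$.

### Method

We embed $\mathbb F_2G$ in a simple Artinian ring whose tensor square has no higher group homology (§3). We show that ranks over this ring are at most von Neumann ranks (§§4–5). Steenrod's cup-$i$ products then force vanishing below the middle dimension (§6). The prime 2 is essential, since the mod $p$ Singer conjecture fails for right-angled Coxeter groups when $p$ is odd [AOS1].

Graphs of division rings were applied to group algebras in [FS, SP, FGS], under restrictions on the groups or the edge maps. We avoid those restrictions by twisting the group algebra with a large field of rational functions.

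Several other ingredients have antecedents. The Tor criterion in Lemma 2.1 follows [JZ, SP]. The half-tree argument in §5 adapts [Li, MSY, SP]. Lemma 4.2 uses a Harder–Narasimhan filtration as in [FW]. The use of squares in characteristic two was suggested by the anisotropy theorem of [PP].

## 2. Localizations

Modules are left modules unless stated otherwise, and "f.g." means finitely generated. A simple Artinian ring $D=M_d(\Delta)$, with $\Delta$ a division ring, has *length* $d$. Its only Sylvester rank function is $\operatorname{rk}_D=\frac1d\operatorname{rk}_\Delta$. Over a ring with a rank function, the image of an idempotent matrix $e$ has *dimension* $\operatorname{rk}e$.

A *localization* $S\to S_\Sigma$ is the universal homomorphism inverting a set $\Sigma$ of square matrices. We use the following standard facts; see [Sch, Ch. 4] for the first two.

- **(L1)** It is a ring epimorphism. For $S_\Sigma$-modules, $\otimes$ and $\operatorname{Tor}_1$ are the same over $S$ and over $S_\Sigma$.
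- **(L2)** (Cramer's rule.) For each matrix $A$ over $S_\Sigma$, some $A\oplus I_s$ is obtained from a matrix over $S$ by multiplying on both sides by invertible matrices. Hence a composite of localizations is a localization.
- **(L3)** Central elements of $S$ remain central. A derivation $\delta$ from $S$ to an $S_\Sigma$-bimodule $B$ extends to $S_\Sigma$, because $s\mapsto(s,\delta s)\in S_\Sigma\ltimes B$ inverts $\Sigma$.

Call an algebra $R$ over a field *$N$-admissible* if it is left and right hereditary, has invariant basis number, and $P^N$ is free for every f.g. projective $P$. Define $\rho(P)$ by $P^N\cong R^{N\rho(P)}$. The *inner rank* $\rho(A)$ of a matrix is the least $\rho(P)$ such that $A$ factors through $P$. Every Sylvester rank function on $R$ is at most $\rho$. Let $Q(R)$ be the localization at all square matrices of full inner rank.

We use two results of Schofield: $\rho$ is a Sylvester rank function [Sch, Ch. 1], and it extends to a Sylvester rank function on $Q(R)$ [Sch, Thm. 7.4]. Part (a) below is also essentially his.

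**Lemma 2.1.** *Let $R$ be $N$-admissible.*

*(a) $Q(R)$ is simple Artinian, of length dividing $N$.*

*(b) If $R\to E$ is a homomorphism to a simple Artinian ring with $\operatorname{Tor}_1^R(E,E)=0$, then it extends to $Q(R)$.*

*Proof.* (a) Write $Q=Q(R)$. By (L2), square matrices of full rank over $Q$ are invertible. Hence so are endomorphisms of a f.g. projective $P$ that have rank $\dim P$.

Let $A$ be a matrix over $Q$. By (L2), some $A\oplus I_s$ factors through $Q\otimes_RP_0$ with $\rho(P_0)=\operatorname{rk}A+s$. Splitting off the block $I_s$ gives $Q\otimes_RP_0=P'\oplus Q^s$, where $A$ factors through $P'$ and $\dim P'=\operatorname{rk}A$.

If $\operatorname{rk}A=0$, then $P'^N\oplus Q^{sN}\cong Q^{sN}$. The inclusion of the second summand has full rank and is therefore invertible, so $P'=0$ and $A=0$. Thus nonzero f.g. projectives have positive dimension, lying in $\frac1N\mathbb Z$. If $A$ is idempotent, its image is a summand of $P'$ of the same dimension, so it is isomorphic to $P'$. Hence $K_0(Q)\otimes\mathbb Q$ is spanned by $[Q]$.

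Let $f$ be a noninvertible endomorphism of an indecomposable f.g. projective $P$. Factor $f=\beta\gamma$ through a projective $P_1$ of smaller dimension, and put $f_1=\gamma\beta$. Repeat until $f_j\in\operatorname{End}P_j$ is invertible, allowing $P_j=0$. Since $f_j^j$ factors through $P$, the module $P_j$ is a proper summand of $P$, hence zero. So $f$ is nilpotent.

Thus indecomposables have local endomorphism rings. By Krull–Schmidt they form a basis of $K_0(Q)$, so there is only one, say $P$. Its nonzero endomorphisms have rank at least $\dim P$, so they are invertible. Finally $Q\cong P^d$ with $1/d\in\frac1N\mathbb Z$, which proves (a).

(b) Let $A$ be an $a\times b$ matrix over $R$. Let $P$ and $I$ be the kernel and image of $R^b\to C=E^b/E^aA$. Since $\operatorname{Tor}_2^R=0$, the group $\operatorname{Tor}_1^R(E,I)$ embeds in $\operatorname{Tor}_1^R(E,C)=0$. Hence $E\otimes_RP\cong E^aA$.

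The module $P$ is projective, so it is a direct sum of f.g. projectives [Al]. The matrix $A$ factors through a finite subsum. This gives $\rho(A)\le\operatorname{rk}_EA$, so matrices of full inner rank become invertible over $E$. ∎

## 3. The rings $D_G$

Fix $\Gamma\in\mathcal T$ and a field $k$. Let $\Omega$ be the disjoint union of countably infinitely many copies of $\Gamma/H$, for every $H\le\Gamma$. Put
$$K=k(x_\omega:\omega\in\Omega),$$
with $\Gamma$ permuting the variables. For $G\le\Gamma$, let $S_G=K*G$ be the skew group ring.

If $X$ is a right and $Y$ a left $S_G$-module, then $G$ acts $K$-semilinearly on $X\otimes_KY$ by $g(a\otimes b)=ag^{-1}\otimes gb$. Resolving $Y$ by free modules gives
$$H_i(G;X\otimes_KY)=\operatorname{Tor}_i^{S_G}(X,Y).$$

If $H\lhd G$ has finite index, then $G/H$ acts faithfully on $K^H$. Galois descent and the normal basis theorem give:

**(Gal)** Every $K^H$-vector space with a semilinear $G/H$-action is a free $k[G/H]$-module.

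**Lemma 3.1 (separation).** *Let $S_G\to D$ be a localization with $D$ simple Artinian. Let $\Xi$ be a $G$-set, and let $\iota_m:\Xi\to\Omega$, $m\in\mathbb N$, be equivariant injections with disjoint images. For any right $D$-module $X$ and left $D$-module $Y$, the maps*
$$\varphi_m:\big(k[\Xi]\otimes_k(X\otimes_KY)\big)_G\to(X\otimes_KY)_G,\qquad \xi\otimes a\otimes b\mapsto ax_{\iota_m\xi}\otimes b,$$
*are jointly injective.*

*Proof.* Since $X$ and $Y$ are projective, we may assume $X=Y=D$. The target is then $D\otimes_{S_G}D=D$. The source $B$ is a $D$-bimodule, generated by the elements $[\xi]=\xi\otimes1\otimes1$. These commute with $K$ and satisfy $g[\xi]g^{-1}=[g\xi]$.

Hence there is a $k$-derivation $\delta_m:S_G\to B$ with $\delta_m(x_{\iota_m\xi})=[\xi]$ that kills $G$ and all other variables. Extend it to $D$ by (L3).

Each element of $S_G$ involves finitely many variables, so it is killed by all but finitely many $\delta_m$. The same holds for each element of $D$, because $\delta(A^{-1})=-A^{-1}\delta(A)A^{-1}$. So for $z=\sum a_i[\xi_i]b_i$ and large $m$,
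$$\delta_m\varphi_m(z)=\delta_m\Big(\sum a_ix_{\iota_m\xi_i}b_i\Big)=z.\qquad∎$$

Such injections exist whenever $\Xi$ is an invariant subset of some $\Gamma/H$. Taking $\Xi=G/H$ with $H\le G$ shows that the maps
$$D\otimes_{S_H}Y\to Y,\qquad a\otimes y\mapsto axy\qquad(x\in K^H)\tag{1}$$
are jointly injective.

**Notation for trees.** Let $G$ act without inversions on a tree, with edges oriented invariantly. Choose representatives $v$ and $e$ of the orbits of vertices and edges, as in Bass–Serre theory. The edge $e$ runs from $o(e)$ to $t_e\tau(e)$, where $o(e)$ and $\tau(e)$ are representatives and $t_e=1$ on a maximal subtree of the quotient graph. The letter $\sigma$ denotes a vertex or an edge. We abbreviate $S_{G_\sigma}$ to $S_\sigma$, and similarly for other rings.

For any $S_G$-ring $E$, the Mayer–Vietoris sequence in group homology ends with
$$\operatorname{Tor}_1^{S_G}(E,E)\to\bigoplus_eE\otimes_{S_e}E\xrightarrow{\ \partial\ }\bigoplus_vE\otimes_{S_v}E\to E\otimes_{S_G}E\to0.\tag{2}$$
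Here $\partial(a\otimes b)=at_e\otimes t_e^{-1}b-a\otimes b$, with the two terms in the summands $\tau(e)$ and $o(e)$ respectively.

Call a simple Artinian $S_G$-ring $E$ *good for $G$* if
$$H_i(H;E\otimes_KE)=0\quad\text{for all }H\le G\text{ and }i>0.$$
A simple Artinian ring containing a good ring is good, since it is projective over that ring on both sides.

**Theorem 3.2.** *For each $G\le\Gamma$ there is a localization $S_G\to D_G$ such that:*

*(a) $D_G$ is simple Artinian and good for $G$;*

*(b) if $E$ is good for $G$, then $S_G\to E$ extends to $D_G$.*

*For $G\in\mathcal T_m$, the length of $D_G$ is bounded in terms of $m$.*

Properties (a) and (b) determine $D_G$ uniquely. They also give inclusions $D_H\subset D_G$ for $H\le G$, and isomorphisms $D_G\cong D_{gGg^{-1}}$ extending conjugation. All these maps are compatible, by (L1).

*Proof.* Induct on $m$, starting with $D_1=K$.

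**Finite extensions.** Let $H\lhd G$ have index $q\le m+2$, with $H\in\mathcal T_m$. Conjugation extends to $D_H$, so we can form the crossed product $D=\bigoplus_{g\in G/H}D_Hg$. It is the localization of $S_G$ at the matrices defining $D_H$, which proves (b).

The ring $D$ is Artinian, of length at most $q$ times that of $D_H$. To see that it is simple, take a nonzero element of least support in a nonzero ideal, and arrange that its support contains the identity coset. The field $K^H$ is central in $D_H$, so the commutators of this element with $K^H$ have smaller support and vanish. Since $G/H$ acts faithfully on $K^H$, the element lies in the simple ring $D_H$. So the ideal is $D$.

Put $W=D\otimes_KD$. For $L\le G$ and $L_0=L\cap H$, induction gives $H_{>0}(L_0;W)=0$. By (Gal), $H_i(L;W)=H_i(L/L_0;W_{L_0})=0$ for $i>0$. This proves (a).

**Trees: construction.** Let $G$ act on a tree with stabilizers in $\mathcal T_m$. Choose $N$, depending only on $m$, divisible by the lengths of all $D_v$. Let $R$ be the localization of $S_G$ at the matrices defining the rings $D_v$. We show that $R$ is $N$-admissible.

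By (L1) and (2), the sequence
$$0\to\bigoplus_eR\otimes_{D_e}R\to\bigoplus_vR\otimes_{D_v}R\to R\to0\tag{3}$$
is exact. Tensoring it with any left or right module gives a projective resolution of length one. So $R$ is hereditary on both sides.

The presentation of $G$ as a graph of groups shows that $R$ is obtained from the $D_v$ by amalgamations and HNN extensions over the $D_e$, followed by a direct limit if the graph is infinite. Here the relations for $D_e$ follow from those for $S_e$, because $S_e\to D_e$ is an epimorphism.

Bergman's theorem [Be, §2] says that, for a coproduct of rings over a common semisimple subring, the monoid of f.g. projectives is the pushout of the corresponding monoids. It also applies to an HNN extension of a ring $A$ over a semisimple ring $C$, whose $2\times2$ matrix ring is $M_2(A)*_{C\times C}M_2(C)$; see also [Di].

Thus the monoid of f.g. projective $R$-modules is generated by modules induced from the $D_v$, subject only to the edge relations. These relations preserve dimension. So $R$ has invariant basis number, and each $P^N$ is free.

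Define $D=D_G=Q(R)$. By (L2) and Lemma 2.1(a), it is a simple Artinian localization of $S_G$, of length dividing $N$.

**Trees: property (b).** A good ring $E$ receives the $D_v$ by induction, so it receives $R$. We have $\operatorname{Tor}_1^R(E,E)=\operatorname{Tor}_1^{S_G}(E,E)=0$, and Lemma 2.1(b) applies.

**Trees: property (a).** Put $W=D\otimes_KD$. By (L1), $H_1(G;W)=0$. Given $H\le G$, put $W'=k[G/H]\otimes_kW$, so that $H_*(H;W)=H_*(G;W')$.

By induction and Shapiro's lemma, $W'$ has no higher homology over any $G_\sigma$. By Mayer–Vietoris it therefore suffices to show that the top map in the following square is injective:
$$\begin{array}{ccc}\bigoplus_eW'_{G_e}&\longrightarrow&\bigoplus_vW'_{G_v}\\ \downarrow&&\downarrow\\ \bigoplus_eW_{G_e}&\longrightarrow&\bigoplus_vW_{G_v}.\end{array}$$
Choose $G$-equivariant injections $\iota_j:G/H\to\Omega$, $j\in\mathbb N$, with disjoint images. Each gives a $G$-map $W'\to W$, $\xi\otimes w\mapsto x_{\iota_j\xi}w$, and hence a commutative square as above.

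The left vertical maps are jointly injective, by Lemma 3.1 applied to $S_e\to D_e$ with $X=Y=D$. The bottom map is injective because $H_1(G;W)=0$. So the top map is injective. ∎

The involution $(\lambda g)^*=g^{-1}\lambda$ of $S_G$ extends to an involution of $D_G$. Indeed, it makes $D_G^{\mathrm{op}}$ a good $S_G$-ring, so (b) applies.

## 4. Recognizing $D_G$ in other rings

A *regular system* is an $S_\Gamma$-ring $U_\Gamma$ with a faithful Sylvester rank function, together with subrings $U_G$ for $G\le\Gamma$, satisfying the following.

- **(U1)** $U_G$ is von Neumann regular and contains $S_G$. Moreover $U_H\subset U_G$ for $H\le G$, and $gU_Gg^{-1}=U_{gGg^{-1}}$.
- **(U2)** $U_G$ commutes with $K^G$.
- **(U3)** For $H\le G$, every f.g. left $U_H$-submodule of $U_G$ is projective.
- **(U4)** For every action of $G$ without inversions on a tree, the map $\partial:\bigoplus_eU_G\otimes_{U_e}U_G\to\bigoplus_vU_G\otimes_{U_v}U_G$ is injective.

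Over a regular ring every module is flat. The f.g. submodules of a f.g. projective module are summands, and are closed under sums and intersections. By induction on $r$, (U3) also holds for submodules of $U_G^r$.

**Theorem 4.1.** *In any regular system, $S_G\to U_G$ extends to $D_G$. Consequently, matrices over $S_G$ have the same rank over $U_G$ as over $D_G$.*

The proof replaces a submodule defined over $U$ by a family of submodules defined over $D$, with the same average dimension.

**Lemma 4.2.** *Let $D\subset U$, with $D$ simple Artinian and $U$ regular with a rank function. Let $V$ be a f.g. $D$-module and $P\subset U\otimes_DV$ a f.g. submodule. For $t\in[0,1]$, the function*
$$\psi_t(F)=\dim\big(P\cap(U\otimes_D F)\big)-t\dim F$$
*on submodules $F\subset V$ has a smallest maximizer $F_t(V,P)$. Moreover:*

*(a) $\int_0^1\dim F_t(V,P)\,dt=\dim P$.*

*(b) A $D$-linear map $\alpha:V\to V'$ carrying $P$ into $P'$ carries $F_t(V,P)$ into $F_t(V',P')$.*

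*Proof.* The function $\psi_t$ is bounded and supermodular:
$$\psi_t(F)+\psi_t(F')\le\psi_t(F+F')+\psi_t(F\cap F').$$
Only finitely many values of $\dim F$ occur. Choose a maximizing sequence of constant dimension, with that dimension as small as possible. Intersections of consecutive terms again form a maximizing sequence. So the sequence is eventually constant, and the maximum is attained. Maximizers are closed under intersection, so there is a smallest one.

The function $h(t)=\max\psi_t$ is continuous and piecewise linear. It satisfies $h(0)=\dim P$ and $h(1)=0$. Wherever it is differentiable, $h'(t)=-\dim F_t(V,P)$. This proves (a).

For (b), let $F$ and $F'$ be the two smallest maximizers. Put $F_0=F\cap\alpha^{-1}F'$ and $F''=F'+\alpha F$. Then $\alpha$ induces an isomorphism $F/F_0\cong F''/F'$, and hence an injection
$$\frac{P\cap (U\otimes F)}{P\cap (U\otimes F_0)}\hookrightarrow\frac{P'\cap (U\otimes F'')}{P'\cap (U\otimes F')}.$$
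Therefore $\psi_t(F)-\psi_t(F_0)\le\psi'_t(F'')-\psi'_t(F')\le0$. So $F_0$ is a maximizer, and $F_0=F$. ∎

**Lemma 4.3.** *In a regular system, let $H\le G$, and suppose the conclusion of Theorem 4.1 holds for $H$ and $G$. For $(V,P)$ as above over $D_H\subset U_H$,*
$$F_t(D_G\otimes_{D_H}V,\ U_G\otimes_{U_H}P)=D_G\otimes_{D_H}F_t(V,P).$$

*Proof.* Call the left side $F$. For $x\in K^H$, the map $a\otimes v\mapsto ax\otimes v$ is an endomorphism of $D_G\otimes_{D_H}V$. By (U2) it preserves $U_G\otimes_{U_H}P$. By Lemma 4.2(b) it preserves $F$.

Let $Y=(D_G\otimes_{D_H} V)/F$, and let $\pi:V\to Y$ be the natural map. If $\sum a_i\otimes v_i\in F$, then $\sum a_ix\pi(v_i)=0$ for all $x\in K^H$. By (1), $\sum a_i\otimes\pi(v_i)=0$ in $D_G\otimes_{D_H}Y$. Hence $F=D_G\otimes_{D_H}\ker\pi$.

By flatness, inducing a submodule of $V$ does not change its value of $\psi_t$. So $\ker\pi$ is the smallest maximizer for $(V,P)$. ∎

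*Proof of Theorem 4.1.* Follow the induction in Theorem 3.2. The trivial group and finite extensions are immediate. In the tree case, write $U=U_G$ and $D=D_G=Q(R)$. Induction gives $D_\sigma\subset U_\sigma$, and hence a map $R\to U$.

Since $\operatorname{rk}_U\le\rho$ on $R$, every finitely presented $R$-module $X$ satisfies
$$\dim (U\otimes_RX)\ge\dim (D\otimes_RX).\tag{4}$$
It suffices to prove equality. Then square matrices of full inner rank have full rank over $U$, so they are invertible.

*Step 1: reduction to diagrams.* A *diagram* $V$ consists of $D_\sigma$-modules $V_\sigma$ and $D_e$-linear maps $\alpha:V_e\to V_{o(e)}$ and $\beta:V_e\to V_{\tau(e)}$. Here $D_e$ acts on $V_{\tau(e)}$ through $d\mapsto t_e^{-1}dt_e$. For an $R$-ring $E$, define
$$\partial_V^E:\bigoplus_eE\otimes_{D_e}V_e\to\bigoplus_vE\otimes_{D_v}V_v,\qquad a\otimes y\mapsto at_e\otimes\beta y-a\otimes\alpha y.$$
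We use the same notation for diagrams over the rings $U_\sigma$, with tensor products over $U_\sigma$.

An $R$-module $X$ gives a *constant diagram*, with $V_\sigma=X$, $\alpha=1$ and $\beta=t_e^{-1}$. By (3), the cokernel of $\partial^R$ for this diagram is $X$. Every diagram is the directed union of its subdiagrams of finite total length. So a finitely presented $X$ is a direct summand of $\operatorname{coker}\partial_V^R$ for some $V$ of finite total length.

Since (4) also holds for the complementary summand, it suffices to prove, for such $V$, that
$$\kappa:=\dim\ker\partial_V^U\ \le\ \dim\ker\partial_V^D.\tag{5}$$

*Step 2: a subdiagram over the $U_\sigma$.* Let $C=\operatorname{coker}\partial_V^U$, a f.g. projective $U$-module. The diagram $(U_\sigma\otimes_{D_\sigma}V_\sigma)$ maps naturally to the constant diagram $C$. Let $P$ be the kernel and $I$ the image. By (U3), each $P_\sigma$ is finitely generated.

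By (U4), $\partial_C^U$ is injective. By flatness, so is $\partial_I^U$. The snake lemma gives $\ker\partial_P^U=\ker\partial_V^U$, and shows that $\operatorname{coker}\partial_P^U\to C$ is injective. The latter map is zero by the definition of $P$. Hence $\partial_P^U$ is onto, and
$$\kappa=\sum_e\dim P_e-\sum_v\dim P_v.$$

*Step 3: averaging.* Put $F_{t,\sigma}=F_t(V_\sigma,P_\sigma)$. Apply Lemmas 4.3 and 4.2(b) to the inclusions $G_e\le G_{o(e)}$ and $t_e^{-1}G_et_e\le G_{\tau(e)}$. They show that, for each $t$, these modules form a subdiagram $F_t\subset V$. Therefore
$$\dim\ker\partial_V^D\ge\dim\ker\partial_{F_t}^D\ge\sum_e\dim F_{t,e}-\sum_v\dim F_{t,v}.$$
Integrating over $t$ and using Lemma 4.2(a) gives (5). ∎

## 5. From characteristic two to von Neumann rank

Write $\operatorname{rk}_G$ for the von Neumann rank of matrices over $\mathbb CG$.

**Proposition 5.1.** *If $k\subset\mathbb C$, there is a regular system whose rank restricts to $\operatorname{rk}_G$ on $kG$.*

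*Proof.* Give $[0,1]^\Omega$ the product Lebesgue measure. Let $\mathcal N_G=L^\infty([0,1]^\Omega)\rtimes G$ with its usual trace, and let $U_G$ be its algebra of affiliated operators. This ring is regular, has a faithful rank function, and is the two-sided Ore localization of $\mathcal N_G$ (compare [Lü, Ch. 8]). Trace-preserving inclusions preserve rank.

Nonzero polynomials in the coordinates are nonzero almost everywhere. So $K$ embeds in $U_1$, and (U1) and (U2) hold.

Let $H\le G$, with conditional expectation $\mathbb E:\mathcal N_G\to\mathcal N_H$. For a column $b\in\mathcal N_G^r$, let $q\in M_r(\mathcal N_H)$ be the support projection of $\mathbb E(bb^*)$. For a row $c$ over $\mathcal N_H$, faithfulness of $\mathbb E$ gives
$$cb=0\iff cq=0.$$
In particular $b=qb$. After clearing denominators, the equivalence also holds for rows over $U_H$. So the entries of $b$ generate a $U_H$-module isomorphic to the projective module $U_H^rq$. Any finite subset of $U_G$ becomes bounded after right multiplication by a unit, which proves (U3).

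Let $a$ be a row over $\mathcal N_G$, and write $a\otimes b=\sum a_i\otimes b_i\in U_G\otimes_{U_H}U_G$. By flatness, $a\otimes b=0$ if and only if $aq=0$.

Let $\mathcal N_G$ act by left multiplication on $L^2(\mathcal N_G)=\bigoplus_gL^2([0,1]^\Omega)g$. For $Z\subset G$, let $p_Z$ be the projection onto the summands indexed by $Z$. We obtain two implications.

(i) If $a\otimes b=0$ and $HZ=Z$, then $ap_Zb=0$. Indeed, $p_Z$ commutes with $\mathcal N_H$, so $ap_Zb=ap_Zqb=aqp_Zb=0$.

(ii) If $ap_Hb=0$, then $a\otimes b=0$. Indeed, evaluating on the vectors $b_j^*$ gives $a\,\mathbb E(bb^*)=0$, so $aq=0$.

To prove (U4), let $z=\sum_ea_e\otimes b_e\in\ker\partial$, with rows $a_e$ and columns $b_e$. Multiplying $z$ on both sides by units, we may assume that all entries are bounded.

Fix a representative edge $e_0$. Let $\mathfrak h$ be the half-tree on its terminal side, and put $Z_v=\{g:g^{-1}v\in\mathfrak h\}$. Then $G_vZ_v=Z_v$. The only edge with exactly one endpoint in $\mathfrak h$ is $e_0$, so
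$$t_ep_{Z_{\tau(e)}}t_e^{-1}-p_{Z_{o(e)}}=\begin{cases}p_{G_{e_0}}&e=e_0,\\0&e\ne e_0.\end{cases}$$
Apply (i) with $Z=Z_v$ to the $v$-component of $\partial z$, and sum over $v$. The result is $a_{e_0}p_{G_{e_0}}b_{e_0}=0$. By (ii), the $e_0$-component of $z$ vanishes. Since $e_0$ was arbitrary, $z=0$. ∎

From now on, $K,S_G,D_G$ refer to $k=\mathbb Q$, and $\bar K,\bar S_G,\bar D_G$ refer to $k=\mathbb F_2$. Let $\mathcal O=\mathbb Z[x_\omega:\omega\in\Omega]_{(2)}$, so that $\mathcal O/2=\bar K$ and $\mathcal O[1/2]=K$.

Let $L_G$ be the localization of $\mathcal O*G$ at all square matrices that become invertible over $\bar D_G$. Then $L_G/2=\bar D_G$. Put
$$A_G=\varprojlim_r L_G/2^r.$$
This construction is compatible with inclusions and conjugations of subgroups.

**Lemma 5.2.** *The ring $A_G$ is $2$-adically complete and has no $2$-torsion, and $A_G/2=\bar D_G$.*

*Proof.* Write $\mathcal S=\mathcal O*G$, $\bar S=\bar S_G$ and $\bar D=\bar D_G$. We have $\operatorname{Tor}^{\bar S}_{>0}(\bar D,\bar D)=0$ and $\bar D\otimes_{\bar S}\bar D=\bar D$. Hence $\operatorname{Ext}^i_{\bar S}(\bar D,\bar D)=\operatorname{Ext}^i_{\bar D}(\bar D,\bar D)=0$ for $i>0$.

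The central non-zero-divisor $2$ gives the change of rings sequence
$$\operatorname{Ext}^i_{\bar S}(\bar D,\bar D)\to\operatorname{Ext}^i_{\mathcal S}(\bar D,\bar D)\to\operatorname{Ext}^{i-1}_{\bar S}(\bar D,\bar D)\to\operatorname{Ext}^{i+1}_{\bar S}(\bar D,\bar D).$$
For $i=2$ it shows that $\operatorname{Ext}^2_{\mathcal S}(\bar D,\bar D)=0$. For $i=1$ it gives an extension $V_2$ of $\bar D$ by $\bar D$ in which multiplication by $2$ maps the quotient isomorphically onto the submodule.

We construct $\mathcal S$-modules $0=V_0\subset V_1\subset V_2\subset\cdots$ with successive quotients $\bar D$ and with $V_{r+1}/V_{r-1}\cong V_2$ as extensions. Given $V_r$, the class of $V_2$ in $\operatorname{Ext}^1_{\mathcal S}(\bar D,V_r/V_{r-1})$ lifts to $\operatorname{Ext}^1_{\mathcal S}(\bar D,V_r)$, because $\operatorname{Ext}^2_{\mathcal S}(\bar D,V_{r-1})=0$. A lift defines $V_{r+1}$. By construction, $2^rV_{r+1}\ne0=2^{r+1}V_{r+1}$.

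By the five lemma, the matrices defining $L_G$ act invertibly on $V_{r+1}$. So $V_{r+1}$ is an $L_G$-module, and $2^rL_G\ne2^{r+1}L_G$. Since $\bar D$ is simple, the bimodule surjection $\bar D\to2^rL_G/2^{r+1}L_G$ is an isomorphism for every $r$. The lemma follows on passing to the limit. ∎

Lifting matrix units from $\bar D_G$ shows that $A_G$ is a matrix ring over a complete, possibly noncommutative, discrete valuation ring with uniformizer $2$. So $\Lambda_G=A_G[1/2]$ is simple Artinian.

**Proposition 5.3.** *The rings $\Lambda_G$ form a regular system for $k=\mathbb Q$.*

*Proof.* Conditions (U1) and (U3) follow from functoriality and the fact that the $\Lambda_G$ are simple Artinian. The ring $\mathcal O^G$ is central in $L_G$ by (L3), hence in $A_G$. This gives (U2).

For (U4), write $A=A_G$. We first show that $A\otimes_{A_\sigma}A$ is $2$-torsion-free and $2$-adically separated.

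Decompose $A/2$ into simple right $\bar D_\sigma$-modules, and lift them to f.g. projective $A_\sigma$-modules $P_i$. The resulting map $\bigoplus P_i\to A$ is an isomorphism mod $2$. Both sides are torsion-free, so it is an isomorphism mod every $2^r$. By completeness, $A$ embeds in $\prod P_i$.

As a left $A_\sigma$-module, $A$ is a directed union of f.g. torsion-free, hence projective, submodules $Y$. Each map $A\otimes Y\to\prod(P_i\otimes Y)\to\prod(P_i\otimes A)$ is injective. So $A\otimes_{A_\sigma}A$ embeds in $\prod(P_i\otimes A)$, which is torsion-free and separated.

Now consider $\partial:\bigoplus_eA\otimes_{A_e}A\to\bigoplus_vA\otimes_{A_v}A$. It is injective mod $2$, by (2) and Theorem 3.2. Its target is torsion-free, so its kernel is $2$-divisible. Its source is separated, so the kernel is zero. Inverting $2$ gives (U4). ∎

**Theorem 5.4.** *For every matrix $B$ over $\mathbb ZG$,*
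$$\operatorname{rk}_{\bar D_G}(B\bmod2)\le\operatorname{rk}_G(B).$$

*Proof.* Diagonalizing over the discrete valuation ring gives $\operatorname{rk}_{\bar D_G}(B\bmod 2)\le\operatorname{rk}_{\Lambda_G}(B)$. Theorem 4.1, applied to the two regular systems, gives $\operatorname{rk}_{\Lambda_G}(B)=\operatorname{rk}_{D_G}(B)=\operatorname{rk}_G(B)$. ∎

## 6. Squares and vanishing

Let $G$ act on a pair of spaces $(X,Y)$. Let $C_*$ be the singular chain complex of $(EG\times X,EG\times Y)$, which consists of free $\mathbb ZG$-modules. For a $G$-module $V$, write
$$\mathcal H^i(V)=H^i(\operatorname{Hom}_G(C_*,V)).$$

**Lemma 6.1.** *Let $G$ act on a perfect field $K'$ of characteristic $2$, and semilinearly on a $K'$-vector space $V$. If $\mathcal H^i(V\otimes_{K'}V)=0$ for all $i<n$, then $\mathcal H^j(V)=0$ for all $j<n/2$.*

*Proof.* Let $\nu$ be the identity plus the flip on $V\otimes_{K'}V$, so that $\nu^2=0$. Put $Z=\ker\nu$ and $B=\operatorname{im}\nu$. The map $v\mapsto v\otimes v$ induces an additive equivariant map $V\to Z/B$. Choosing a basis shows that it is bijective, because $K'$ is perfect. We thus have exact sequences of $G$-modules
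$$0\to Z\to V\otimes_{K'} V\to B\to0,\qquad0\to B\to Z\to V\to0.$$

Let $2j<n$, and assume inductively that $\mathcal H^i(V)=0$ for $i<j$. Consider the exact sequences
$$\mathcal H^{i-1}(B)\to\mathcal H^i(Z)\to\mathcal H^i(V\otimes_{K'} V),\qquad\mathcal H^{i-1}(V)\to\mathcal H^i(B)\to\mathcal H^i(Z).$$
By induction on $i$, they give $\mathcal H^i(Z)=\mathcal H^i(B)=0$ for $i\le j$. So it suffices to lift every $V$-valued $j$-cocycle $u$ to a $Z$-valued cocycle.

Steenrod [St] constructs natural maps $\Delta_i$ of degree $i$ from mod $2$ singular chains to their tensor square. They satisfy
$$\partial\Delta_i+\Delta_i\partial=(1+\mathrm{flip})\Delta_{i-1},\qquad\Delta_{-1}=0,$$
and $\Delta_j(s)=s\otimes s$ for every $j$-simplex $s$. By naturality, $c_i=(u\otimes u)\Delta_i$ is an equivariant relative cochain of degree $2j-i$. We have
$$\delta c_i=\nu c_{i-1},\qquad c_j(s)=u(s)\otimes u(s).$$

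Put $b_{-1}=0$. Suppose that $c_i+\nu b_{i-1}$ is a cocycle, as it is for $i=0$. Its degree is less than $n$, so it equals $\delta b_i$ for some cochain $b_i$. Then
$$\delta(c_{i+1}+\nu b_i)=\nu c_i+\nu(c_i+\nu b_{i-1})=0.$$
Continuing, we reach the cocycle $c_j+\nu b_{j-1}$. It takes values in $Z$ and lifts $u$. ∎

### Proof of Theorem B

Take $\Gamma=G$ and $\bar D=\bar D_G$. In case 1, let $(X,Y)=(M,\partial M)$. In case 2, let $(X,Y)=(\mathrm{pt},\emptyset)$.

*Step 1: duality.* If an $\mathbb F_2G$-module $W$ is free over every finite subgroup, then
$$\mathcal H^i(W)\cong H_{n-i}(G;W).\tag{6}$$
In case 2 this is Poincaré duality for $G$.

In case 1, let $P_*$ be the mod $2$ cellular chain complex of $(M,\partial M)$. It is a bounded complex of finite sums of modules $\mathbb F_2[G/F]$ with $F$ finite. Its dual $P^\vee=\operatorname{Hom}_G(P,\mathbb F_2G)$ is the complex of compactly supported cochains. Since $M$ is a contractible manifold, the cohomology of $P^\vee$ is $\mathbb F_2$, concentrated in degree $n$.

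For finite $F$, the module $W$ has no higher homology or cohomology over $F$, and the norm $W_F\to W^F$ is an isomorphism. Hence $\mathcal H^*(W)$ is computed by
$$\operatorname{Hom}_G(P,W)\cong P^\vee\otimes_{\mathbb F_2G}W\simeq P^\vee\otimes^{\mathbf L}_{\mathbb F_2G}W.$$
This proves (6).

*Step 2: vanishing in characteristic two.* Let $K'$ be the perfect closure of $\bar K$. It has a $\bar K$-basis $\Xi$ consisting of the monomials in the $x_\omega$ with exponents in $\mathbb Z[\frac12]\cap[0,1)$. The group $G$ permutes $\Xi$ and fixes $1\in\Xi$.

Regard $\bar D$ as a left $\bar S_G$-module, and put $V=K'\otimes_{\bar K}\bar D$. Then $\bar D$ is a direct summand of $V$ as a $G$-module. Applying the involution of $\bar D$ to the first factor gives an isomorphism of $G$-modules
$$V\otimes_{K'}V\cong\mathbb F_2[\Xi]\otimes_{\mathbb F_2}(\bar D\otimes_{\bar K}\bar D),$$
where $\bar D\otimes_{\bar K}\bar D$ carries the action of §3.

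By Theorem 3.2(a) and Shapiro's lemma, this module has no higher $G$-homology. By (Gal), it is free over finite subgroups. So (6) gives $\mathcal H^i(V\otimes_{K'}V)=0$ for $i<n$. Lemma 6.1 now yields
$$\mathcal H^j(\bar D)=0\qquad(j<n/2).\tag{7}$$

*Step 3: $L^2$-Betti numbers.* The complex $C_*$ is chain homotopy equivalent to a complex of free modules $(\mathbb ZG)^{r_j}$ with each $r_j$ finite. In case 1 this holds because there are finitely many orbits of cells and their stabilizers are finite, hence of type $FP_\infty$. In case 2 it holds because $G$ is of type $FP$.

Let $d_j$ be the differentials of this complex. For $j<n/2$, Theorem 5.4 and (7) give
$$b_j^{(2)}(X,Y;G)=r_j-\operatorname{rk}_Gd_j-\operatorname{rk}_Gd_{j+1}\le r_j-\operatorname{rk}_{\bar D}d_j-\operatorname{rk}_{\bar D}d_{j+1}=0.$$
By $L^2$-Poincaré duality, the left side equals $b_{n-j}^{(2)}(G)$. When $Y=\emptyset$, it also equals $b_j^{(2)}(G)$. ∎

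### Proof of Theorem A

By Theorem B it suffices to show that $G\in\mathcal T$. We show by downward induction on $i$ that the stabilizers of all components of $M_i$ lie in a single class $\mathcal T_m$. For $M_{r+1}$ they are finite by properness, and of bounded order by cocompactness.

Suppose that the stabilizers for $M_{i+1}$ lie in $\mathcal T_m$, and let $M'$ be a component of $M_i$. Form the bipartite graph whose vertices are the components of $M_{i+1}$ and of $F_i$ in $M'$, with one edge for each side of each collar. It is a tree because $M'$ is simply connected. The stabilizer of $M'$ acts on it without inversions.

The stabilizer of a component of $F_i$ has a subgroup of index at most two that preserves its sides. That subgroup stabilizes an adjacent component of $M_{i+1}$. Thus all vertex stabilizers lie in $\mathcal T_{m+1}$, and the stabilizer of $M'$ lies in $\mathcal T_{m+2}$. ∎

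### Proof of Corollary C

(1) A Haken hierarchy lifts to a hierarchy of the universal cover [OS], so the fundamental group lies in $\mathcal T$. Finitely generated right-angled Artin groups are iterated HNN extensions of the trivial group, so groups that virtually embed in them also lie in $\mathcal T$. Apply Theorem B(2).

(2) A finitely generated Coxeter group virtually embeds in a finitely generated right-angled Artin group [HW]. Under the hypothesis on the nerve, a torsion-free subgroup of finite index is a Poincaré duality group of dimension $n$ [Da, Ch. 10]. Apply Theorem B(2) and the multiplicativity of $L^2$-Betti numbers under finite index.

(3) The expression in parentheses is the Euler characteristic of the right-angled Coxeter group $W_L$ [CD]. By (2), it equals $(-1)^mb_m^{(2)}(W_L)$. ∎
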